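\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ah}{a_{\mathrm{hom}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\title{\textbf{Critical anomaly of the homogenized conductivity for Ising and random-cluster composites in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
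We consider a composite whose microstructure is drawn from a random-cluster measure or from an Ising lattice gas, and ask how its homogenized conductivity depends on the temperature or the field. In every dimension $d\geq2$ and at every finite contrast, we bound the increments of the conductivity from above and below by constant multiples of the increments of the density, assuming only that the density is H\"older continuous. As a consequence, the conductivity has the critical singularity of the internal energy, as the Fisher--Langer law predicts, for the random-cluster composites of the Ising model in all dimensions, including three, and of the planar Potts models with at most four states. On the critical isotherm of the lattice gas, it has the singularity of the order parameter.
\end{abstract}

\tableofcontents

\section{Introduction}

By the work of Kozlov \cite{Koz} and of Papanicolaou and Varadhan \cite{PV}, a medium with a stationary, ergodic and uniformly elliptic conductivity $a$ behaves on large scales like a homogeneous one. Its effective conductivity in the direction $e$ is
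\begin{equation}\label{ahom}
e\cdot \ah e=\langle \nabla u\cdot a\nabla u\rangle,\qquad\text{where}\quad -\nabla\cdot a\nabla u=0\ \text{ in }\R^d,\quad u(x)=e\cdot x+\phi(x),
\end{equation}
the corrector $\phi$ is sublinear, and $\langle\cdot\rangle$ is the average. When the microstructure is in thermal equilibrium, $\ah$ is a function of the thermodynamic parameters. We are interested in the singularity of this function at a critical point.

Physics gives a precise answer. Fisher and Langer \cite{FL} argued in 1968 that the resistivity of a ferromagnet inherits the singularity $|T-T_c|^{1-\alpha}$ of the internal energy, so that its temperature derivative behaves like the specific heat; see also \cite{AHB}. Their argument concerns weak scattering of electrons. The same law was then predicted for the effective coefficients of classical heterogeneous media, such as the dielectric constant of a near-critical fluid \cite{SH,SBMG,Onu} and the conductivity of an Ising resistor network \cite{PFF}. A companion prediction is that the part of the conductivity which is odd in the field follows the order parameter \cite{PFF}. These claims rest on expansions at small contrast, on scaling hypotheses and on simulations. They are not obvious, because $\ah$ is a nonlocal function of the microstructure, and other exponents are indeed observed at infinite contrast \cite{BK}. To our knowledge, no proof was available in dimension three or for Potts models with more than two states, even at small contrast.

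The dependence of $\ah$ on the law of $a$ is well understood when the modified regions are chosen \textbf{independently} of the background. In that case Mourrat \cite{Mou} obtained a first-order expansion, and Duerinckx and Gloria \cite{DG} proved analyticity. A change of temperature is not of this type: it modifies a small fraction $\Delta$ of the medium, at places which are strongly correlated with the medium itself. Meyers' estimate then bounds the change of $\ah$ only by a small power of $\Delta$. The \textbf{large-scale regularity theory} of Armstrong and Smart \cite{AS}, extended to correlated fields by Armstrong and Mourrat \cite{AM} and by Gloria, Neukamm and Otto \cite{GNO}, provides high moments of $\nabla u$. But even stretched exponential moments, combined with H\"older's inequality, lose a power of $\log\frac1\Delta$ and give no lower bound.

In this paper we prove that the change of $\ah$ is exactly of order $\Delta$, uniformly up to the critical point. For the random-cluster model $\Delta$ is essentially the change of the energy, and for the lattice gas it is the change of the order parameter. Both predictions follow, for the composites defined in Section \ref{sec:ass}. We use neither integrability nor the value or existence of any critical exponent.

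As in \cite{GO}, we measure the sensitivity of $\ah$ to one cell by the energy of $u$ in that cell, and we control this energy by large-scale regularity. The new point is that large-scale regularity survives \emph{conditioning on the cell being modified}. We construct a monotone coupling of two Gibbs measures for which this conditioning costs only a factor $\exp(CR^{d-1})$ on a box of size $R$, however small $\Delta$ is. Regularity at scale $R$, on the other hand, fails only with probability $\exp(-R^{d-1/2})$. The coupling is of the classical sequential type, as in \cite{BM,DM}.

Section \ref{sec:res} contains the setting and the results. In Section \ref{sec:str} we outline the argument and state the intermediate results, which are proved in Section \ref{sec:proofs}. Two appendices collect the inputs from homogenization theory and from the theory of the critical Ising model.

\section{Assumptions, notations and main results}\label{sec:res}

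\subsection{Assumptions and notations}\label{sec:ass}

\textbf{Assumptions on the ensemble.} Let $d\geq2$. We consider two families $(\mu_t)_{t\in\R}$ of probability measures on configurations $\omega\in\{0,1\}^I$.
\begin{itemize}
\item[(RC)] \emph{Random-cluster model.} $I$ is the set of edges of $\Z^d$, and $\mu_t$ is the wired random-cluster measure with cluster weight $q>1$ and edge parameter $p=e^t/(1+e^t)$. The critical value of $t$ is $t_c$.
\item[(LG)] \emph{Lattice gas.} $I=\Z^d$, and $\mu_t$ is the law of $\omega=(1+\sigma)/2$ in the plus state of the Ising model with weight $\exp(J\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$, where $J\geq0$ and $h=t/2$. The critical value of $J$ is $J_c$.
\end{itemize}
These measures are ergodic under translations and invariant under the symmetries of $\Z^d$. The \emph{density} $\rho(t):=\mu_t(\omega_i=1)$ does not depend on $i\in I$.

\medskip\noindent
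\textbf{Assumptions on the coefficient field.} The \emph{cells} $(K_i)_{i\in I}$ are the Voronoi cells of the midpoints of the edges in case (RC), and the unit cubes centered at the sites in case (LG). Fix $\lambda\in(0,1)$ and two distinct probability measures $\nu_0,\nu_1$ on $[\lambda,1]$ such that $\nu_1$ stochastically dominates $\nu_0$. Let $g_0\leq g_1$ be their quantile functions and $\bar g:=\int_0^1(g_1-g_0)>0$. Let $(Y_i)_{i\in I}$ be independent uniform variables on $[0,1]$, independent of $\omega$. We set
\begin{equation}\label{coef}
a(x):=g_{\omega_i}(Y_i)\qquad\text{for }x\in K_i .
\end{equation}
The basic example is the two-phase composite $\nu_0=\delta_\lambda$, $\nu_1=\delta_1$, for which $a$ is a function of $\omega$ alone.

\medskip\noindent
\textbf{General notations.} We denote by $\Lambda_n\subset I$ the set of edges, respectively sites, contained in $[-n,n]^d$. The \emph{base point} of a site $x$, or of an edge $\{x,x+e_k\}$, is $x$. The set of indices with base point $0$ is $I_0$. We write $\omega_U$ for the restriction of $\omega$ to $U$, $|\zeta|$ for the number of ones in a finite configuration $\zeta$, and $\mu(f)$ for the mean of $f$ under $\mu$. The ball of radius $R$ centered at $0$ is $B_R$, and $\|f\|_R:=(\fint_{B_R}|f|^2)^{1/2}$. For a $\Z^d$-stationary field $f$,
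\[
\langle f\rangle:=\E\int_{[0,1)^d}f=\sum_{i\in I_0}\E\int_{K_i}f .
\]
A \emph{dyadic} number is one of $1,2,4,\dots$. The symbol $\lesssim$ stands for $\leq C\times$, and $\asymp$ for $\lesssim$ in both directions. The constants $c,C>0$ may change from line to line.

\medskip\noindent
\textbf{Gibbs properties.} Let $U\subset I$ be finite. In case (RC), $\partial U$ is the set of vertices which belong both to an edge in $U$ and to an edge outside $U$, and the boundary condition $\xi_U(\omega)$ is the partition of $\partial U$ induced by the open paths outside $U$. In case (LG), $\partial U$ is the outer vertex boundary and $\xi_U(\omega):=\omega_{\partial U}$. Boundary conditions are partially ordered, coarser partitions being larger. The extreme ones are denoted by $0$ and $1$. The map $\xi_U$ is non-decreasing, and for $U\subset U'$ the value $\xi_U(\omega)$ is determined by $\xi_{U'}(\omega)$ and $\omega_{U'\setminus U}$. The finite-volume measures have the form
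\[
\mu^\xi_{U,t}(\zeta)\propto e^{t|\zeta|}w_U^\xi(\zeta),\qquad \zeta\in\{0,1\}^U,
\]
where $w^\xi_U(\zeta)$ is $q$ to the power of the number of clusters of $\zeta$ wired according to $\xi$, respectively the Ising weight at zero field. We use the following standard facts \cite{Gri,FV}, in which $C$ depends only on $d$ and on $q$ or $J$.
\begin{itemize}
\item[(G1)] $\mu_t=\lim_n\mu^1_{\Lambda_n,t}$. Under $\mu_t$, the law of $\omega_U$ given $\omega_{I\setminus U}$ is $\mu_{U,t}^{\xi_U(\omega)}$.
\item[(G2)] $\mu^\xi_{U,t}(\zeta)\leq e^{C|\partial U|}\mu^{\xi'}_{U,t}(\zeta)$ and $\mu^\xi_{U,t}(\zeta)\leq e^{|t-t'||U|}\mu^{\xi}_{U,t'}(\zeta)$ for all $\xi,\xi',t,t',\zeta$.
\item[(G3)] $\mu^\xi_{U,t}$ is stochastically non-decreasing in $\xi$ and $t$. With (G1), it follows that $\mu_t(\omega_i=1\,|\,\omega_P=\eta)$ is non-decreasing in $t$ and $\eta$ for every finite $P\subset I$.
\item[(G4)] $\mu^\xi_{\{i\},t}(\omega_i=1)=(1+e^{-t-b})^{-1}$ for some $b=b(\xi)$ with $|b|\leq C$.
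\end{itemize}

\noindent
\textbf{Homogenization theory.} Fix a unit vector $e$. For a $\Z^d$-stationary ergodic field $a$ with values in $[\lambda,1]$, there is a solution $u=e\cdot x+\phi$ of $\nabla\cdot a\nabla u=0$ such that $\nabla\phi$ is a stationary function of $a$, $\langle|\nabla\phi|^2\rangle<\infty$, $\langle\nabla\phi\rangle=0$ and
\begin{equation}\label{sublin}
\lim_{R\to\infty}R^{-1}\Big\|\phi-\fint_{B_R}\phi\Big\|_R=0\qquad\text{almost surely.}
\end{equation}
All the fields that we consider have a law with the symmetries of the cube. Hence $\ah$ is a scalar in $[\lambda,1]$, with $\langle a\nabla u\rangle=\ah e$ and $\langle a|\nabla u|^2\rangle=\ah$. We write $\ah(t)$ for the homogenized conductivity of \eqref{coef} when $\omega$ has law $\mu_t$.

\subsection{Quantitative results}

Our main result compares the conductivity with the density.

\begin{theorem}[Increments of the conductivity]\label{main}
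Consider (RC) or (LG). Let $T\geq1$ and $t_0\in[-T,T]$, and assume that for some $H<\infty$ and $\gamma\in(0,1]$
\begin{equation}\label{holder}
|\rho(s)-\rho(t_0)|\leq H|s-t_0|^\gamma\qquad\text{for all }s\in\R .
\end{equation}
Then for all $t\in[-T,T]\setminus\{t_0\}$ we have $\rho(t)\neq\rho(t_0)$ and
\begin{equation}\label{mainest}
c\leq\frac{\ah(t)-\ah(t_0)}{\rho(t)-\rho(t_0)}\leq C .
\end{equation}
The constants $0<c\leq C<\infty$ depend only on $d,\lambda,T,H,\gamma$, on a lower bound for $\bar g$, and on $q$ or an upper bound for $J$.
\end{theorem}

In the language of exponents, \eqref{holder} only asks that $\alpha<1$ for (RC), and that $\delta<\infty$ for (LG). We verify it in the next three corollaries, which are therefore unconditional.

\begin{cor}[Random-cluster composites]\label{corRC}
Let $q=2$ and $d\geq2$, or $1<q\leq4$ and $d=2$. For $-T\leq t<t'\leq T$, with $t\leq t_c$ if $d\geq3$,
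\[
\ah(t')-\ah(t)\asymp\rho(t')-\rho(t),
\]
with constants independent of $t$ and $t'$. In particular $|\ah(t)-\ah(t_c)|\asymp|\rho(t)-\rho(t_c)|$ on both sides of $t_c$.
\end{cor}

This can be expressed in terms of spins, for a composite whose definition does not involve the temperature. Let $q\geq2$ be an integer. Let $\sigma$ follow the $q$-state Potts model with weight $\exp(\beta\sum_{x\sim y}\one_{\sigma_x=\sigma_y})$ and monochromatic boundary condition. Let $\cE(\beta)$ be the probability that two given neighbors agree, which is minus the internal energy per edge. Given $\sigma$, we assign independent conductivities to the cells of the edges $\{x,y\}$, with law $\nu_=$ if $\sigma_x=\sigma_y$ and law $\nu_{\neq}$ otherwise. Both are fixed laws on $[\lambda,1]$. We call $\ah^{\mathrm{spin}}(\beta)$ the resulting homogenized conductivity.

\begin{cor}[Fisher--Langer law]\label{corFL}
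Let $q=2$ and $d\geq2$, or $q\in\{3,4\}$ and $d=2$. Assume that $\nu_=$ stochastically dominates $\nu_{\neq}$, that the two laws are distinct, and that for some $\beta_0\in(0,\beta_c)$
\begin{equation}\label{overlap}
\nu_=\geq e^{-\beta_0}\nu_{\neq}\qquad\text{as measures.}
\end{equation}
Then there are $c,C>0$ such that for $\beta_0\leq\beta<\beta'\leq\beta_c+1$, with $\beta\leq\beta_c$ if $d\geq3$,
\[
c\,\frac{\cE(\beta')-\cE(\beta)}{\beta'-\beta}-C\ \leq\ \frac{\ah^{\mathrm{spin}}(\beta')-\ah^{\mathrm{spin}}(\beta)}{\beta'-\beta}\ \leq\ C\,\frac{\cE(\beta')-\cE(\beta)}{\beta'-\beta}+C .
\]
\end{cor}

In this range the slope of the conductivity thus diverges if and only if the specific heat does, and at the same rate. If $|\cE(\beta)-\cE(\beta_c)|=|\beta-\beta_c|^{1-\alpha+o(1)}$ with $\alpha>0$, the conductivity has the same exponent on both sides of $\beta_c$. An admissible choice is $\nu_{\neq}=\delta_\lambda$ and $\nu_==s\delta_1+(1-s)\delta_\lambda$, for any $\lambda\in(0,1)$ and any $0<s<1-e^{-\beta_c}$.

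The last corollary concerns the dependence on the field. We write $m(J,h)=2\rho-1$ for the magnetization.

\begin{cor}[Lattice gas]\label{corLG}
Consider (LG) in dimension $d\geq2$. Uniformly in $0\leq J\leq J_c$ and $-1\leq h<h'\leq1$,
\[
\ah(J,h')-\ah(J,h)\asymp m(J,h')-m(J,h).
\]
\end{cor}

\begin{rem}
Whatever is known about $\rho$ now transfers to $\ah$. For instance, for the two-phase Ising checkerboard and $0<h\leq1$, the results of \cite{CGN} and \cite{AF} give
\[
\ah(J_c,h)-\ah(J_c,0)\asymp\begin{cases}h^{1/15}&\text{if }d=2,\\ h^{1/3}&\text{if }d\geq5.\end{cases}
\]
For the specific heat of the planar random-cluster model we refer to \cite{DM,Th}.
\end{rem}

\begin{rem}
Several things are not proved here. We do not show that the ratio in \eqref{mainest} has a limit at the critical point. For $d\geq3$, Corollaries \ref{corRC} and \ref{corFL} compare a low temperature with the critical one, but not two low temperatures with each other. Condition \eqref{overlap} allows any contrast, but excludes conductivities that are a deterministic function of $\one_{\sigma_x=\sigma_y}$. Finally, we prove nothing about the value of $\alpha$ in dimension three.
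\end{rem}

\section{Structure of the proof}\label{sec:str}

From now on $t_0$ and $t\neq t_0$ are as in Theorem \ref{main}, and
\[
\mu:=\mu_{t_0},\qquad\mu':=\mu_t,\qquad\Delta:=|\rho(t)-\rho(t_0)| .
\]
Constants depend only on the parameters listed in that theorem. A coupling $(\omega,\omega')$ of $\mu$ and $\mu'$ is \emph{ordered} if almost surely $\omega\leq\omega'$ when $t>t_0$, and $\omega\geq\omega'$ when $t<t_0$. In an ordered coupling, each event $D_i:=\{\omega_i\neq\omega_i'\}$ has probability $\Delta$.

\subsection{Main steps and heuristic arguments}

Take a stationary ordered coupling, and suppose for simplicity that the composite has two phases. The primal and dual variational principles (Lemma \ref{var}) give
\[
|\ah(t)-\ah(t_0)|\asymp\Delta\sum_{i\in I_0}\E\Big[\int_{K_i}|\nabla u|^2\,\Big|\,D_i\Big],
\]
where $u$ is the solution associated with $\omega$. We must show that the conditional expectation is of order one, uniformly as $\Delta\to0$. This takes three steps.
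\begin{itemize}
\item[I)] The integral is bounded above and below in terms of a minimal radius $r_*$, beyond which solutions are close to harmonic functions (Lemmas \ref{camp} and \ref{ucp}).
\item[II)] Harmonic approximation fails at scale $R$ with probability at most $C\exp(-R^{d-1/2})$, even at the critical point (Proposition \ref{ld}). Indeed, by \eqref{holder}, the medium differs on a small volume fraction from a medium made of independent blocks.
\item[III)] For a suitable coupling, an event of probability $\varepsilon$ in a box of size $R$ has conditional probability at most $\exp(CR^{d-1})\varepsilon^{2^{-d}}$ given $D_i$ (Proposition \ref{coupling}). The reason is that a disagreement coming from far away reaches the box only through its boundary condition.
\end{itemize}
Since $d-\frac12>d-1$, the radius $r_*$ has rapidly decaying tails conditionally on $D_i$.

\subsection{Variational and deterministic results}

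\begin{lemma}[Comparison of two media]\label{var}
Let $a,a'$ be jointly $\Z^d$-stationary fields with values in $[\lambda,1]$. Assume that each is ergodic, with scalar homogenized conductivity $\ah$, respectively $\ah'$. Let $u$ be the solution associated with $a$, and $W:=\langle|a'-a||\nabla u|^2\rangle$. Then $|\ah'-\ah|\leq\lambda^{-2}W$. Moreover $\ah'-\ah\geq\lambda^2W$ if $a'\geq a$, and $\ah-\ah'\geq\lambda^2W$ if $a'\leq a$.
\end{lemma}

Let $\theta>0$. We call the ball $B_R$ \emph{good} for $a$ if, for every $v\in H^1(B_R)$ with $\nabla\cdot a\nabla v=0$, there is a harmonic function $\bar v$ on $B_{R/4}$ such that
\begin{equation}\label{good}
\|v-\bar v\|_{R/4}\leq R^{1-\theta}\|\nabla v\|_R .
\end{equation}
The \emph{minimal radius} $r_*\in[1,\infty]$ is the smallest dyadic number such that $B_R$ is good for all dyadic $R\geq r_*$. The next lemma is the usual Campanato iteration \cite{AL,AS,GNO}. We include the proof because we also need the lower bound.

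\begin{lemma}[Bounds at the minimal radius]\label{camp}
There are a dyadic $R_0\geq d$ and constants $c_0,C_0>0$, depending only on $d,\lambda,\theta$, with the following property. If $u=e\cdot x+\phi$ solves $\nabla\cdot a\nabla u=0$ in $\R^d$ and satisfies \eqref{sublin}, then for every dyadic $R\geq r_*\vee R_0$
\begin{equation}\label{twobounds}
\|\nabla u\|_{2R}\leq C_0\qquad\text{and}\qquad\Big\|u-\fint_{B_R}u\Big\|_R\geq c_0R .
\end{equation}
\end{lemma}

\begin{lemma}[Lower bound in one cell]\label{ucp}
For each $R\geq d$ there is $c(R)>0$ with the following property. If $a$ takes values in $[\lambda,1]$ and is constant on each cell, and if $u$ solves $\nabla\cdot a\nabla u=0$ in $B_{2R}$ and satisfies \eqref{twobounds}, then $\int_{K_i}|\nabla u|^2\geq c(R)$ for all $i\in I_0$.
\end{lemma}

\subsection{Large-scale regularity results}

Assumption \eqref{holder} is used only through the following lemma.

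\begin{lemma}[Influence of the boundary]\label{mix}
For all integers $\ell\geq1$,
\[
\mu^1_{\Lambda_\ell,t_0}(|\zeta|)-\mu^0_{\Lambda_\ell,t_0}(|\zeta|)\lesssim\ell^{d-\gamma/2}.
\]
\end{lemma}

\begin{proposition}[Probability of a bad ball]\label{ld}
Let $a$ be given by \eqref{coef} with $\omega$ of law $\mu$. There is $\theta>0$ such that for all $R\geq1$
\[
\PP(B_R\text{ is not good for }a)\leq C\exp(-R^{d-1/2}).
\]
\end{proposition}

\subsection{Conditioning on a disagreement}

The results of this subsection do not require \eqref{holder}.

\begin{lemma}[Disagreement of boundary conditions]\label{bc}
We have $|t-t_0|\lesssim\Delta$. Moreover, for every ordered coupling, every integer $R\geq1$ and every set $U$ contained in a translate of $\Lambda_R$,
\begin{equation}\label{bcest}
\PP\big(\xi_U(\omega)\neq\xi_U(\omega')\big)\leq e^{CR^{d-1}}\Delta .
\end{equation}
\end{lemma}

\begin{proposition}[Coupling]\label{coupling}
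There is a $\Z^d$-stationary ordered coupling of $\mu$ and $\mu'$ such that, for every integer $R\geq1$, every translate $\Lambda$ of $\Lambda_R$, every $i\in\Lambda$ and every event $A$ depending only on the coordinates in $\Lambda$,
\begin{equation}\label{coupest}
\PP(\{\omega\in A\}\cap D_i)\leq e^{CR^{d-1}}\mu(A)^{2^{-d}}\Delta .
\end{equation}
\end{proposition}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of the variational and deterministic results}

\subsubsection{Proof of Lemma \ref{var}: Comparison of two media}

Let $u'$ be the solution associated with $a'$. The gradient of a sublinear corrector is orthogonal, for $\langle\cdot\rangle$, to every jointly stationary, square integrable, divergence-free field. Hence $\ah'=\langle\nabla u\cdot a'\nabla u'\rangle$ and $\ah=\langle a\nabla u\cdot\nabla u'\rangle$. By the Cauchy--Schwarz inequality and $\langle a'|\nabla u'|^2\rangle=\ah'$,
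\[
\ah'\leq\langle a'|\nabla u|^2\rangle\qquad\text{and}\qquad\frac{\ah^2}{\ah'}\leq\Big\langle\frac{a^2}{a'}|\nabla u|^2\Big\rangle .
\]
Subtracting $\ah=\langle a|\nabla u|^2\rangle$ from both inequalities, we get
\[
\frac{\ah'}{\ah}\Big\langle\frac a{a'}(a'-a)|\nabla u|^2\Big\rangle\leq\ah'-\ah\leq\big\langle(a'-a)|\nabla u|^2\big\rangle .
\]
The three claims follow, since both ratios lie in $[\lambda,\lambda^{-1}]$.\qed

\subsubsection{Proof of Lemma \ref{camp}: Bounds at the minimal radius}

Let $N\geq16$ be dyadic and $R_j:=N^jR$. Let $l_j$ be the best affine approximation of $u$ in $L^2(B_{R_j})$, and set $b_j:=\nabla l_j$ and $E_j:=R_j^{-1}\|u-l_j\|_{R_j}$. By \eqref{sublin} we have $E_j\to0$ and $b_j\to e$. In particular $S:=\sup_j(E_j+|b_j|)$ is finite.

By Caccioppoli's inequality, $\|\nabla u\|_{R_{j+1}/2}\lesssim S$. The ball $B_{R_{j+1}/2}$ is good, so there is a harmonic $\bar u$ with $\|u-\bar u\|_{R_{j+1}/8}\lesssim R_{j+1}^{1-\theta}S$. The interior $C^2$ estimate for $\bar u-l_{j+1}$ and the triangle inequality yield
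\[
E_j\leq CN^{-1}E_{j+1}+CN^{1+d/2}R_{j+1}^{-\theta}S .
\]
Fix $N$ such that $CN^{-1}\leq\frac12$. Summing over $j$ and using $E_j\to0$, we obtain $\sum_jE_j\lesssim R^{-\theta}S$. Since $l_j-l_{j+1}$ is the projection of $u-l_{j+1}$ on the affine functions in $L^2(B_{R_j})$, we also have $|b_j-b_{j+1}|\lesssim E_{j+1}$. Therefore
\[
\sup_j\,(E_j+|b_j-e|)\leq CR^{-\theta}S .
\]
If $R_0$ is large, this gives first $S\leq2$ and then $|b_0|\geq\frac12$. The first bound in \eqref{twobounds} follows from $\|\nabla u\|_{R_1/2}\lesssim S$. The second holds because $b_0\cdot x$ is an orthogonal projection of $u-\fint_{B_R}u$ in $L^2(B_R)$.\qed

\subsubsection{Proof of Lemma \ref{ucp}: Lower bound in one cell}

Note that $K_i\subset B_R$. Suppose that the claim fails along a sequence $(a_n,u_n)$, normalized by $\fint_{B_R}u_n=0$. Only finitely many cells meet $B_{2R}$. Along a subsequence, $a_n\to a$ uniformly on $B_{2R}$, and $u_n\to u$ weakly in $H^1(B_{2R})$ and strongly in $L^2(B_{2R})$. The limit solves $\nabla\cdot a\nabla u=0$, is not constant by \eqref{twobounds}, and satisfies $\nabla u=0$ on $K_i$.

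Assume that $\nabla u=0$ on $K_j\cap B_{2R}$, and that $K_j$ and $K_k$ share a facet with a relative interior point $x\in B_{2R}$. In a small ball around $x$ we have $a\nabla u=a|_{K_k}\nabla u$. Hence $u$ is harmonic in this ball, and thus constant there. As $u$ is also harmonic in the interior of the convex set $K_k\cap B_{2R}$, it is constant on that set. Every cell meeting $B_{2R}$ is reached from $K_i$ by finitely many such steps, along a generic segment. So $u$ is constant, a contradiction.\qed

\subsection{Proof of the large-scale regularity results}

\subsubsection{Proof of Lemma \ref{mix}: Influence of the boundary}

Write $\mu^b_s:=\mu^b_{\Lambda_\ell,s}$ and let $\tau:=\ell^{-1/2}$. By Jensen's inequality and (G2),
\[
\tau\mu^1_{t_0}(|\zeta|)\leq\log\mu^1_{t_0}(e^{\tau|\zeta|})\leq C\ell^{d-1}+\log\mu^0_{t_0}(e^{\tau|\zeta|})=C\ell^{d-1}+\int_{t_0}^{t_0+\tau}\mu^0_s(|\zeta|)\,ds .
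\]
By (G1) and (G3), the integrand is at most $|\Lambda_\ell|\rho(t_0+\tau)$. Exchanging the roles of $0$ and $1$ and replacing $\tau$ by $-\tau$, we find in the same way
\[
-\tau\mu^0_{t_0}(|\zeta|)\leq C\ell^{d-1}-\int_{t_0-\tau}^{t_0}\mu^1_s(|\zeta|)\,ds\leq C\ell^{d-1}-\tau|\Lambda_\ell|\rho(t_0-\tau).
\]
We add the two inequalities, divide by $\tau$ and use \eqref{holder}.\qed

\subsubsection{Proof of Proposition \ref{ld}: Probability of a bad ball}

We may assume that $R$ is large. Set $\ell:=\lfloor R^{1/(8d)}\rfloor$.

\medskip\noindent
\textbf{Step 1. Comparison with independent blocks.} We call \emph{blocks} the translates of $\Lambda_\ell$ by $(2\ell+1)\Z^d$. They are disjoint, and the cells which belong to no block fill a fraction $\lesssim\ell^{-1}$ of $B_R$. Let $M\asymp(R/\ell)^d$ be the number of blocks having a cell that meets $B_R$.

Reveal $\omega$ on these $M$ blocks one after the other. By (G1) and (G3), the conditional law of each block lies stochastically between $\mu^0_{\Lambda_\ell,t_0}$ and $\mu^1_{\Lambda_\ell,t_0}$. We can therefore construct $\omega^0\leq\omega\leq\omega^1$ on these blocks, independently of $(Y_i)$, in such a way that the blocks of $\omega^b$ are independent with law $\mu^b_{\Lambda_\ell,t_0}$ for each $b\in\{0,1\}$. We apply Hoeffding's inequality to $|\omega^0|$ and to $|\omega^1|$, with deviation $M|\Lambda_\ell|/\ell$. Together with Lemma \ref{mix}, this gives
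\[
|\omega^1|-|\omega^0|\lesssim M\ell^{d-\gamma/2}
\]
outside an event of probability at most $2\exp(-2M\ell^{-2})\leq2\exp(-cR^{d-1/4})$.

Extend $\omega^0$ by independent samples to all the other blocks, and by $0$ outside the blocks. Let $a^0$ be the field \eqref{coef} built from $\omega^0$ and the same $(Y_i)$. Outside the exceptional event,
\begin{equation}\label{close}
|\{x\in B_R:a(x)\neq a^0(x)\}|\lesssim\ell^{-\gamma/2}|B_R| .
\end{equation}

\noindent
\textbf{Step 2. Harmonic approximation for $a^0$.} Let $L$ be a multiple of $2\ell+1$ by a large integer depending only on $d$. The field $a^0(L\,\cdot)$ is $\Z^d$-stationary and has unit range of dependence. Its law has the symmetries of the cube, so its homogenized matrix is scalar. We apply Theorem \ref{AKMthm} of Appendix \ref{appA} with $s=d-\frac14$ and radius $R/(2L)$. Note that $(1-\frac1{8d})s\geq d-\frac38$. Hence, outside an event of probability $2\exp(-cR^{d-3/8})$, for every solution $v^0$ of $\nabla\cdot a^0\nabla v^0=0$ in $B_{R/2}$ there is a harmonic $\bar v$ on $B_{R/4}$ with
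\begin{equation}\label{happrox}
\|v^0-\bar v\|_{R/4}\lesssim R^{1-\alpha_0/2}\|\nabla v^0\|_{R/2}.
\end{equation}

\noindent
\textbf{Step 3. Conclusion.} Assume \eqref{close} and \eqref{happrox}. Let $v$ solve $\nabla\cdot a\nabla v=0$ in $B_R$, and let $v^0\in v+H^1_0(B_{R/2})$ solve $\nabla\cdot a^0\nabla v^0=0$. The energy estimate, H\"older's inequality with \eqref{close}, and the interior Meyers estimate for $v$ give
\[
\|\nabla(v-v^0)\|_{R/2}\lesssim\|(a-a^0)\nabla v\|_{R/2}\lesssim\ell^{-\alpha_1}\|\nabla v\|_R
\]
for some $\alpha_1=\alpha_1(d,\lambda,\gamma)>0$. By Poincar\'e's inequality and \eqref{happrox},
\[
\|v-\bar v\|_{R/4}\lesssim R\,(\ell^{-\alpha_1}+R^{-\alpha_0/2})\|\nabla v\|_R .
\]
For $\theta$ small and $R$ large, this implies \eqref{good}. The two exceptional events have total probability at most $C\exp(-R^{d-1/2})$.\qed

\subsection{Proof of the results on disagreements}

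\subsubsection{Proof of Lemma \ref{bc}: Disagreement of boundary conditions}

Let $t^-<t^+$ be the two parameters and $\omega^-\leq\omega^+$ the two configurations. By (G1), (G3) and (G4), with $\xi^\pm:=\xi_{\{i\}}(\omega^\pm)$,
\[
\Delta=\E\big[\mu^{\xi^+}_{\{i\},t^+}(\omega_i)-\mu^{\xi^-}_{\{i\},t^-}(\omega_i)\big]\geq\E\big[\mu^{\xi^-}_{\{i\},t^+}(\omega_i)-\mu^{\xi^-}_{\{i\},t^-}(\omega_i)\big]\geq c\,(t^+-t^-).
\]
This is the first claim.

Let $\Lambda\supset U$ be a translate of $\Lambda_R$. The configurations differ on $\Lambda$ with probability at most $|\Lambda|\Delta$. Since $\xi_U(\omega)$ is determined by $\xi_\Lambda(\omega)$ and $\omega_\Lambda$, it suffices to prove \eqref{bcest} for $U=\Lambda$. In case (LG), the probability is at most $|\partial\Lambda|\Delta$. In case (RC), we claim that for distinct partitions $\xi\leq\xi'$ of $\partial\Lambda$,
\begin{equation}\label{gap}
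\mu^{\xi'}_{\Lambda,t^-}(|\zeta|)-\mu^{\xi}_{\Lambda,t^-}(|\zeta|)\geq e^{-CR^{d-1}} .
\end{equation}
By (G3), we may assume that $\xi'$ is obtained from $\xi$ by merging two classes. Let $S$ be the event that these two classes are connected in $\zeta$ wired according to $\xi$. Dropping the indices $\Lambda$ and $t^-$, we have $\mu^{\xi'}(\zeta)\propto q^{\one_S(\zeta)}\mu^\xi(\zeta)$, and so
\[
\mu^{\xi'}(S)-\mu^\xi(S)\geq\tfrac{q-1}q\,\mu^\xi(S)\,\mu^\xi(S^c).
\]
The event $S$ occurs if a fixed path of at most $2dR$ edges is open. The event $S^c$ occurs if all the edges of $\Lambda$ touching $\partial\Lambda$ are closed. By (G4), both have probability at least $e^{-CR^{d-1}}$. In a monotone coupling of $\mu^\xi$ and $\mu^{\xi'}$, the configurations thus differ with probability at least $e^{-CR^{d-1}}$. This proves \eqref{gap}.

Finally, (G1), (G3) and \eqref{gap} yield
\[
|\Lambda|\Delta=\E\big[\mu^{\xi_\Lambda(\omega^+)}_{\Lambda,t^+}(|\zeta|)-\mu^{\xi_\Lambda(\omega^-)}_{\Lambda,t^-}(|\zeta|)\big]\geq e^{-CR^{d-1}}\,\PP\big(\xi_\Lambda(\omega^+)\neq\xi_\Lambda(\omega^-)\big),
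\]
which is \eqref{bcest}.\qed

\subsubsection{Proof of Proposition \ref{coupling}: Coupling}

\textbf{Step 1. Construction.} A \emph{triadic block} of level $k\geq0$ is the set of indices whose base point lies in a cube $3^k(z+(-\frac12,\frac12)^d)$ with $z\in\Z^d$. We enumerate $I=\{i_1,i_2,\dots\}$ so that every triadic block is an interval. This is possible because the blocks are nested and those with $z=0$ exhaust $I$. Given independent uniform variables $V_n$ on $[0,1]$, define recursively
\[
\omega_{i_n}:=\one\{V_n\leq\mu(\omega_{i_n}=1\,|\,\omega_{i_1},\dots,\omega_{i_{n-1}})\},
\]
and define $\omega'$ likewise from $\mu'$ and the same $V_n$. By (G3), this coupling is ordered. Given $V_1,\dots,V_n$, the law of $\omega$ is $\mu$ conditioned on the revealed values of $\omega$, and similarly for $\omega'$.

It suffices to prove \eqref{coupest} for this coupling. Indeed, all its translates then satisfy \eqref{coupest}, which only involves local events. A weak limit point of their averages over large cubes is a stationary ordered coupling which satisfies \eqref{coupest}.

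\medskip\noindent
\textbf{Step 2. Events in one block.} Let $Q$ be a triadic block such that $U:=Q\cup\{i\}$ lies in a translate of $\Lambda_{CR}$. Let $\cF$ be the $\sigma$-algebra generated by the variables $V_n$ used before $Q$. Let $\cA\subset\{0,1\}^Q$ be an $\cF$-measurable random set with $\mu^0_{Q,t_0}(\cA)\leq\varepsilon$. We show that
\begin{equation}\label{oneblock}
\PP(\{\omega_Q\in\cA\}\cap D_i)\leq e^{CR^{d-1}}\varepsilon\Delta .
\end{equation}
By (G1) and (G2),
\begin{equation}\label{condA}
\PP(\omega_Q\in\cA\,|\,\cF)\leq e^{CR^{d-1}}\varepsilon .
\end{equation}
If $i$ comes before $Q$, then $D_i\in\cF$ and \eqref{oneblock} follows. We therefore assume that $i$ lies in $Q$ or comes after it, so that no index of $U$ has been revealed.

Let $\kappa$ and $\kappa'$ be the laws of $\omega_U$ and $\omega_U'$ given $\cF$. With $\xi:=\xi_U(\omega)$ and $\xi':=\xi_U(\omega')$, property (G1) gives
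\[
\kappa=\E[\mu^\xi_{U,t_0}\,|\,\cF],\qquad\kappa'=\E[\mu^{\xi'}_{U,t}\,|\,\cF].
\]
Set $\pi:=\PP(\xi\neq\xi'\,|\,\cF)$. By (G2), every measure $\mu^\xi_{U,t_0}$ is pointwise at most $e^{CR^{d-1}}\kappa$. Using (G2) once more, we get, pointwise,
\[
\kappa'\geq e^{-|t-t_0||U|}\,\E[\one_{\xi=\xi'}\,\mu^\xi_{U,t_0}\,|\,\cF]\geq(1-X)\,\kappa,\qquad X:=|t-t_0||U|+e^{CR^{d-1}}\pi .
\]
In the same way $\kappa\geq(1-X)\kappa'$. By Lemma \ref{bc},
\begin{equation}\label{EX}
\E[X]\leq e^{CR^{d-1}}\Delta .
\end{equation}
Suppose that $X\leq\frac12$. For all events $F,F'\subset\{0,1\}^U$ with $F'$ nonempty, we then have
\begin{equation}\label{ratio}
\kappa'(F\,|\,F')\geq(1-X)^2\kappa(F\,|\,F')\geq(1-2X)\,\kappa(F\,|\,F').
\end{equation}
Fix $\zeta\in\{0,1\}^Q$. The indices of $Q$ are revealed consecutively. Hence $\PP(\omega_Q=\omega_Q'=\zeta\,|\,\cF)$ is the product, over these indices, of the smaller of the two conditional probabilities of following $\zeta$. By \eqref{ratio}, it is at least $(1-2X)^{|Q|}\kappa(\omega_Q=\zeta)$. Thus
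\[
\PP(\omega_Q=\zeta,\ \omega_Q'\neq\zeta\,|\,\cF)\leq2X|Q|\,\kappa(\omega_Q=\zeta).
\]
Since the coupling is ordered, \eqref{ratio} applied to $\{\omega_i=1\}$ and to its complement also gives
\[
\PP(D_i\,|\,\cF,\ \omega_Q=\omega_Q'=\zeta)=\big|\kappa'(\omega_i=1\,|\,\omega_Q=\zeta)-\kappa(\omega_i=1\,|\,\omega_Q=\zeta)\big|\leq2X .
\]
Altogether,
\[
\PP(\{\omega_Q=\zeta\}\cap D_i\,|\,\cF)\leq2(|Q|+1)X\,\kappa(\omega_Q=\zeta),
\]
and this bound is trivial when $X>\frac12$. We sum over $\zeta\in\cA$, use \eqref{condA}, and take the expectation with the help of \eqref{EX}. This proves \eqref{oneblock}.

\medskip\noindent
\textbf{Step 3. General events.} Assume that $A$ is nonempty. Cover $\Lambda$ by $m\leq2^d$ triadic blocks $Q_1,\dots,Q_m$ of the same level, each meeting $\Lambda$ and of side at most $9R$. We list them in the order in which they are revealed. Let $\mathsf P:=\bigotimes_j\mu^0_{Q_j,t_0}$ and $\varepsilon:=\mathsf P(A)^{1/m}$. By (G1) and (G2), applied to one block after the other, $\mathsf P(A)\leq e^{CR^{d-1}}\mu(A)$. Hence
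\begin{equation}\label{epsbound}
\varepsilon\leq\mathsf P(A)^{2^{-d}}\leq e^{CR^{d-1}}\mu(A)^{2^{-d}} .
\end{equation}
Set $f_j(\zeta_1,\dots,\zeta_j):=\mathsf P(A\,|\,\zeta_1,\dots,\zeta_j)$ and
\[
\cA_j:=\big\{\zeta\in\{0,1\}^{Q_j}:\ f_j(\omega_{Q_1},\dots,\omega_{Q_{j-1}},\zeta)\geq\varepsilon^{-1}f_{j-1}(\omega_{Q_1},\dots,\omega_{Q_{j-1}})>0\big\}.
\]
The set $\cA_j$ is known before $Q_j$ is revealed, and $\mu^0_{Q_j,t_0}(\cA_j)\leq\varepsilon$ by Markov's inequality. If $\omega\in A$, the values of $f_0,\dots,f_m$ along $\omega$ are positive and go from $\varepsilon^m$ to $1$. Therefore $\omega_{Q_j}\in\cA_j$ for some $j$. Estimate \eqref{coupest} now follows from \eqref{oneblock}, \eqref{epsbound} and a union bound.\qed

\subsection{Proof of the main results}

\subsubsection{Proof of Theorem \ref{main}: Increments of the conductivity}

By Lemma \ref{bc}, $\Delta>0$. Take the coupling of Proposition \ref{coupling} and a family $(Y_i)$ independent of it. Let $a$ and $a'$ be the fields \eqref{coef} built from $\omega$ and $\omega'$ with the same $(Y_i)$. They are jointly stationary and ordered. By Lemma \ref{var}, $\ah(t)-\ah(t_0)$ has the sign of $t-t_0$, as does $\rho(t)-\rho(t_0)$, and its modulus is comparable to
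\[
W=\sum_{i\in I_0}\E\Big[\one_{D_i}\,g(Y_i)\int_{K_i}|\nabla u|^2\Big],\qquad g:=g_1-g_0\in[0,1].
\]
It remains to show that $W\asymp\Delta$.

Let $\theta$ be as in Proposition \ref{ld}. The event that $B_R$ is not good for $a$ depends only on $(\omega_j,Y_j)_{j\in\Lambda_{CR}}$. We apply \eqref{coupest} for fixed $(Y_j)$, then Jensen's inequality, then Proposition \ref{ld}. For $i\in I_0$, this gives
\[
\PP(B_R\text{ is not good}\,|\,D_i)\leq e^{CR^{d-1}}\big(C\exp(-R^{d-1/2})\big)^{2^{-d}}\leq C\exp(-cR^{d-1/2}).
\]
Summing over dyadic scales, we obtain for dyadic $R$
\begin{equation}\label{tail}
\PP(r_*>R\,|\,D_i)\leq C\exp(-cR^{d-1/2}).
\end{equation}

By Lemma \ref{camp}, $\int_{K_i}|\nabla u|^2\lesssim(r_*\vee R_0)^d$. Together with \eqref{tail}, this yields $W\lesssim\Delta$.

For the lower bound, fix a dyadic $R\geq R_0$ for which the right-hand side of \eqref{tail} is at most $\bar g/2$. On $\{r_*\leq R\}$, Lemmas \ref{camp} and \ref{ucp} give $\int_{K_i}|\nabla u|^2\geq c(R)$. Since $Y_i$ is independent of $D_i$,
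\[
W\geq c(R)\Big(\E[\one_{D_i}g(Y_i)]-\PP(D_i\cap\{r_*>R\})\Big)\geq\tfrac12c(R)\,\bar g\,\Delta .
\]
This completes the proof.\qed

\subsubsection{Proof of Corollary \ref{corRC}: Random-cluster composites}

We have to check \eqref{holder} uniformly in $t_0\leq t_c$, and uniformly in all $t_0$ if $d=2$. Let $i\in I_0$ and $n\geq1$. In both models, $\rho(s)$ lies between $\mu^0_{\Lambda_n,s}(\omega_i)$ and $\mu^1_{\Lambda_n,s}(\omega_i)$. The derivatives in $s$ of these two quantities are covariances bounded by $|\Lambda_n|$. Hence
\begin{equation}\label{sandwich}
|\rho(s)-\rho(t_0)|\leq\mu^1_{\Lambda_n,t_0}(\omega_i)-\mu^0_{\Lambda_n,t_0}(\omega_i)+Cn^d|s-t_0| .
\end{equation}
Under $\mu^1_{\Lambda_n,t_0}$, condition on the set of vertices connected to $\partial\Lambda_n$. The edges which do not touch this set follow a free measure, which is dominated by $\mu^0_{\Lambda_n,t_0}$. If $i$ touches this set and is open, then $0\leftrightarrow\partial\Lambda_n$. Thus, for $t_0\leq t_c$,
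\[
\mu^1_{\Lambda_n,t_0}(\omega_i)-\mu^0_{\Lambda_n,t_0}(\omega_i)\leq\mu^1_{\Lambda_n,t_0}(0\leftrightarrow\partial\Lambda_n)\leq\mu^1_{\Lambda_n,t_c}(0\leftrightarrow\partial\Lambda_n).
\]
Moreover,
\begin{equation}\label{onearm}
\mu^1_{\Lambda_n,t_c}(0\leftrightarrow\partial\Lambda_n)\leq Cn^{-c}.
\end{equation}
For $d=2$ and $1\leq q\leq4$, this follows from the crossing estimates of \cite{DST}. For $q=2$ and $d\geq3$, it is Proposition \ref{arm} in Appendix \ref{appB}. Optimizing \eqref{sandwich} in $n$ gives \eqref{holder} uniformly in $t_0\leq t_c$.

The same argument applies to the density $\rho^{\mathrm{free}}$ of the free measure. For $d=2$, planar duality gives $\rho(s)=1-\rho^{\mathrm{free}}(2t_c-s)$, which covers $t_0\geq t_c$. We conclude by Theorem \ref{main}, with the smaller of the two parameters as $t_0$.\qed

\subsubsection{Proof of Corollary \ref{corFL}: Fisher--Langer law}

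Let $p:=1-e^{-\beta}$ and $t:=\log(e^\beta-1)$, and define $p',t'$ from $\beta'$ in the same way. In the Edwards--Sokal coupling \cite[Section 4.6]{Gri}, given $\sigma$, the edges $\{x,y\}$ are open independently with probability $p\one_{\sigma_x=\sigma_y}$, and $\omega$ has law $\mu_t$. In particular $\rho(t)=p\,\cE(\beta)$. As $\cE$ is non-decreasing,
\begin{equation}\label{rhoE}
c\,(\cE(\beta')-\cE(\beta))\leq\rho(t')-\rho(t)\leq\cE(\beta')-\cE(\beta)+\beta'-\beta .
\end{equation}
Set
\[
\nu_0:=\nu_{\neq},\qquad\nu_1^\beta:=\nu_{\neq}+p^{-1}(\nu_=-\nu_{\neq}).
\]
By \eqref{overlap}, $\nu_1^\beta$ is a probability measure. It dominates $\nu_0$, and $\bar g$ is at least the difference of the means of $\nu_=$ and $\nu_{\neq}$. Let $\ah(s;\beta)$ be the conductivity of \eqref{coef} for $\mu_s$ and $(\nu_0,\nu_1^\beta)$. Since $p\nu_1^\beta+(1-p)\nu_0=\nu_=$, we have $\ah^{\mathrm{spin}}(\beta)=\ah(t;\beta)$. By Corollary \ref{corRC}, uniformly in $\beta$,
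\begin{equation}\label{part1}
\ah(t';\beta)-\ah(t;\beta)\asymp\rho(t')-\rho(t).
\end{equation}

Next, $\nu_1^{\beta'}=\frac p{p'}\nu_1^\beta+(1-\frac p{p'})\nu_0$. So the medium of $\ah(t';\beta')$ is obtained from that of $\ah(t';\beta)$ by resampling each cell from $\nu_0$ with probability $1-p/p'$, independently of everything else. Lemma \ref{var} and this independence give
\begin{equation}\label{part2}
|\ah(t';\beta')-\ah(t';\beta)|\leq\lambda^{-2}(1-p/p')\langle|\nabla u|^2\rangle\lesssim\beta'-\beta .
\end{equation}
The claim follows from \eqref{rhoE}, \eqref{part1} and \eqref{part2}.\qed

\subsubsection{Proof of Corollary \ref{corLG}: Lattice gas}

At $t_0=0$, the difference $\mu^1_{\Lambda_n,0}(\omega_0)-\mu^0_{\Lambda_n,0}(\omega_0)$ is the magnetization at the origin with plus spins outside $\Lambda_n$. For $J\leq J_c$, it is at most $Cn^{-c}$ by Griffiths' inequality, the Edwards--Sokal coupling and \eqref{onearm} with $q=2$. Hence $m(J,0)=0$, and \eqref{sandwich} gives $|m(J,h)|\leq C|h|^\gamma$ for some $\gamma>0$, uniformly in $J\leq J_c$. The function $m(J,\cdot)$ is odd and non-decreasing, and it is concave on $[0,\infty)$ by the GHS inequality. Therefore
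\[
|m(J,h')-m(J,h)|\leq2m(J,|h'-h|)\lesssim|h'-h|^\gamma .
\]
So \eqref{holder} holds uniformly in $t_0$ and $J\leq J_c$, and Theorem \ref{main} applies.\qed

\appendix

\section{Harmonic approximation under a finite range of dependence}\label{appA}

The following statement is \cite[Proposition 3.2]{AKM}, combined with Poincar\'e's inequality. It goes back to \cite{AS}.

\begin{theorem}\label{AKMthm}
Let $s\in(0,d)$. There are $\alpha_0>0$ and $C<\infty$, depending only on $d,\lambda,s$, with the following property. Let $a$ be a $\Z^d$-stationary field with values in $[\lambda,1]$ and unit range of dependence, and let $R\geq1$. With probability at least $1-2\exp(-(R/C)^s)$, for every $v\in H^1(B_R)$ with $\nabla\cdot a\nabla v=0$ there is $\bar v$ with $\nabla\cdot\ah\nabla\bar v=0$ in $B_{R/2}$ and
\[
\|v-\bar v\|_{R/2}\leq CR^{1-\alpha_0}\|\nabla v\|_R .
\]
\end{theorem}

\section{One-arm estimate for the critical Ising model}\label{appB}

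\begin{proposition}\label{arm}
Estimate \eqref{onearm} holds for $q=2$ and $d\geq3$.
\end{proposition}

This result is not new. For $d\geq4$ it is proved, with the sharp exponent, in \cite{EGPS}. For $d=3$ it is the subject of the recent preprint \cite{Pei}. We give a short proof to keep the paper self-contained. It uses the currents of \cite{ADS}, the two-arm estimate of \cite{AKN}, a version of which was applied to currents in \cite{Hut}, and Cerf's idea \cite{Cerf} of passing from distant points to neighbors by a lower bound on the two-point function. For the switching lemma and the correlation inequalities, see \cite{DC}.

\begin{proof}
Let $J=J_c$, $n\geq2$, $V:=[-n,n]^d\cap\Z^d$ and $\partial V:=\{x\in V:|x|_\infty=n\}$. For $S\subset V$, let $G_S$ be the two-point function on $S$ with free boundary condition. Let $m_z(S)$ be the magnetization at $z$ of the model on $S$ in which the spins of $S\cap\partial V$ are fixed to $+1$. We set $m_z(S):=0$ for $z\notin S$, and $m_z:=m_z(V)$. Let $M$ be the value of $m_0$ for the box of radius $2n$. By Griffiths' inequality, $m_x\geq M$ for all $x\in V$. By the Edwards--Sokal coupling, it suffices to show $M\lesssim n^{-c}$.

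A current $\mathbf n$ on $S$ has weight $\prod_fJ^{\mathbf n_f}/\mathbf n_f!$, the product being over the edges $f$ in $S$. Let $Z^0(S)$ be the total weight of the currents without sources, and $Z^+(S)$ that of the currents with all sources in $\partial V$. For $b,b'\in\{0,+\}$, let $\mathbf P_S^{b,b'}$ be the law of two independent currents of these types. An edge is \emph{open} if their sum is positive on it, and $\cC_x$ is the open cluster of $x$. Given $\cC_x=A$, the currents on $S\setminus A$ have law $\mathbf P^{b,b'}_{S\setminus A}$. We write $\mathbf E$ for the expectation under $\mathbf P_V^{+,0}$.

\medskip\noindent
\textbf{Step 1.} Proof that for all $z\in S\subset V$,
\begin{equation}\label{B1}
\mathbf P^{+,0}_S(z\leftrightarrow\partial V)\geq\tfrac12m_z(S)^2 .
\end{equation}
For $z\in A\subset S\setminus\partial V$, the probability $\mathbf P_S^{b,b'}(\cC_z=A)$ is equal to
\[
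\frac{Z^b(S\setminus A)}{Z^b(S)}\,\frac{Z^{b'}(S\setminus A)}{Z^{b'}(S)}
\]
times a factor which does not depend on $b,b'$. Its value for $(+,0)$ is thus the geometric mean of its values for $(+,+)$ and $(0,0)$. The switching lemma gives $\mathbf P^{+,+}_S(z\leftrightarrow\partial V)=m_z(S)^2$. Summing over $A$ with the Cauchy--Schwarz inequality, we get $\mathbf P_S^{+,0}(z\not\leftrightarrow\partial V)\leq(1-m_z(S)^2)^{1/2}$, whence \eqref{B1}.

\medskip\noindent
\textbf{Step 2.} Let $N$ be the number of edges whose endpoints lie in two distinct clusters that both meet $\partial V$. We prove that
\begin{equation}\label{B2}
\mathbf E[N]\lesssim n^{d-1/3}.
\end{equation}
Condition on the parities of the two currents, and call an edge \emph{even} if both currents are even on it. The other edges are open, and the even edges are open independently with probability $r:=1-\cosh^{-2}J$. For $A\subset V$, let $\tau(A)$ be the number of even edges touching $A$, and let $\Sigma(A)$ be the sum of $r-\one_{\text{open}}$ over these edges. With sums and unions taken over the clusters $\cC$ meeting $\partial V$,
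\[
\sum_\cC\Sigma(\cC)=\Sigma\Big(\bigcup_\cC\cC\Big)+rN .
\]
Explore $\bigcup\cC$ from $\partial V$, one even edge at a time. By optional stopping, the first term on the right has mean zero. Likewise, exploring $\cC_x$ for $x\in\partial V$ shows that $\Sigma(\cC_x)=\mathcal M^x_{\tau(\cC_x)}$, where $\mathcal M^x$ is a martingale which starts at $0$ and has increments bounded by $1$. Doob's inequality on dyadic intervals gives $\mathbf E\max_{1\leq k\leq d|V|}(\mathcal M_k^x)^2/k\lesssim\log n$. Since $\sum_\cC\tau(\cC)\leq2d|V|$, the Cauchy--Schwarz inequality yields
\[
r\,\mathbf E[N]\leq\Big(\mathbf E\sum_{\cC:\,\tau(\cC)>0}\frac{\Sigma(\cC)^2}{\tau(\cC)}\Big)^{1/2}(2d|V|)^{1/2}\lesssim(n^{d-1}\log n)^{1/2}\,n^{d/2},
\]
and \eqref{B2} follows.

\medskip\noindent
\textbf{Step 3. Conclusion.} The infrared bound gives $G_V(x,y)\lesssim|x-y|^{-1}$. We can thus choose an integer $1\leq\ell\lesssim M^{-2}$ such that $G_V(x,y)\leq M^2/4$ whenever $|x-y|_\infty=\ell$. If $\ell>n/4$, then $M\lesssim n^{-1/2}$ and we are done. Otherwise, let $|x|_\infty\leq n/2$ and $B:=\{z\in\Z^d:|z-x|_\infty\leq\ell\}$. At $J_c$, the sum of $G_B(x,y)$ over $|y-x|_\infty=\ell$ is bounded below by a constant \cite{DT}. We fix such a $y$ with $G_B(x,y)\gtrsim\ell^{1-d}$.

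Consider the pairs of currents in which the first has $y$ as its only source outside $\partial V$ and the second has no source. After division by $Z^+(V)Z^0(V)$, their total weight is $m_y$. The pairs with $y\notin\cC_x$ contribute $\mathbf E[m_y(V\setminus\cC_x)]$. By the switching lemma, the others contribute $m_xG_V(x,y)$. Since $m_y(V\setminus\cC_x)\leq m_y$, estimate \eqref{B1} implies
\begin{equation}\label{B3}
\mathbf E\big[\one_{x\leftrightarrow\partial V}\,m_y(V\setminus\cC_x)\big]\geq m_y\,\mathbf P_V^{+,0}(x\leftrightarrow\partial V)-m_xG_V(x,y)\geq\tfrac14M^3 .
\end{equation}

Let $\mathcal N$ be the set of points of $B\setminus\cC_x$ adjacent to $\cC_x$. If $y\notin\cC_x$, the Simon--Lieb inequality in the form of \cite{DT} and Griffiths' inequality give, respectively,
\[
G_B(x,y)\lesssim\sum_{z\in\mathcal N}G_{B\setminus\cC_x}(y,z)\qquad\text{and}\qquad m_z(V\setminus\cC_x)\geq G_{B\setminus\cC_x}(y,z)\,m_y(V\setminus\cC_x).
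\]
By the Cauchy--Schwarz inequality, it follows that
\[
\sum_{z\in\mathcal N}m_z(V\setminus\cC_x)^2\gtrsim\ell^{2-3d}\,m_y(V\setminus\cC_x)^2,
\]
which is trivially true if $y\in\cC_x$. When $x\leftrightarrow\partial V$, each $z\in\mathcal N$ connected to $\partial V$ yields a different edge counted by $N$. We condition on $\cC_x$, apply \eqref{B1} in $V\setminus\cC_x$, and use \eqref{B3} with Jensen's inequality. The expected number of edges counted by $N$ and touching $B$ is then at least $c\,\ell^{2-3d}M^6$. Summing over $x$ and using \eqref{B2}, we get
\[
n^d\ell^{2-3d}M^6\lesssim\ell^dn^{d-1/3}.
\]
As $\ell\lesssim M^{-2}$, we conclude that $M^{8d+2}\lesssim n^{-1/3}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334, 2015.

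\bibitem{AF} M. Aizenman and R. Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44, 1986.

\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111, 1987.

\bibitem{AHB} S. Alexander, J. S. Helman and I. Balberg. Critical behavior of the electrical resistivity in magnetic systems. \emph{Phys. Rev. B} 13, 1976.

\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

\bibitem{AM} S. Armstrong and J.-C. Mourrat. Lipschitz regularity for elliptic equations with random coefficients. \emph{Arch. Ration. Mech. Anal.} 219, 2016.

\bibitem{AS} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.

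\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.

\bibitem{BK} P. J. M. Bastiaansen and H. J. F. Knops. Correlated percolation and the correlated resistor network. \emph{J. Phys. A} 30, 1997.

\bibitem{BM} J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22, 1994.

\bibitem{CGN} F. Camia, C. Garban and C. M. Newman. The Ising magnetization exponent on $\Z^2$ is $1/15$. \emph{Probab. Theory Related Fields} 160, 2014.

\bibitem{Cerf} R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43, 2015.

\bibitem{DG} M. Duerinckx and A. Gloria. Analyticity of homogenized coefficients under Bernoulli perturbations and the Clausius--Mossotti formulas. \emph{Arch. Ration. Mech. Anal.} 220, 2016.

\bibitem{DC} H. Duminil-Copin. Lectures on the Ising and Potts models on the hypercubic lattice. arXiv:1707.00520.

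\bibitem{DM} H. Duminil-Copin and I. Manolescu. Planar random-cluster model: scaling relations. \emph{Forum Math. Pi} 10, 2022.

\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\leq q\leq4$. \emph{Comm. Math. Phys.} 349, 2017.

\bibitem{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.

\bibitem{EGPS} D. van Engelenburg, C. Garban, R. Panis and F. Severo. One-arm exponents of the high-dimensional Ising model. arXiv:2510.23423.

\bibitem{FL} M. E. Fisher and J. S. Langer. Resistive anomalies at magnetic critical points. \emph{Phys. Rev. Lett.} 20, 1968.

\bibitem{FV} S. Friedli and Y. Velenik. \emph{Statistical mechanics of lattice systems}. Cambridge University Press, 2017.

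\bibitem{GNO} A. Gloria, S. Neukamm and F. Otto. A regularity theory for random elliptic operators. \emph{Milan J. Math.} 88, 2020.

\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.

\bibitem{Gri} G. Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem{Hut} T. Hutchcroft. Continuity of the Ising phase transition on nonamenable groups. arXiv:2007.15625.

\bibitem{Koz} S. M. Kozlov. Averaging of random operators. \emph{Mat. Sb.} 109(151), 1979.

\bibitem{Th} \emph{Mixing-rate and thermal exponents for planar random-cluster models}. Preprint, arXiv:2612.12312.

\bibitem{Mou} J.-C. Mourrat. First-order expansion of homogenized coefficients under Bernoulli perturbations. \emph{J. Math. Pures Appl.} 103, 2015.

\bibitem{Onu} A. Onuki. Electric field effects near critical points. arXiv:cond-mat/0309650.

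\bibitem{PV} G. C. Papanicolaou and S. R. S. Varadhan. Boundary value problems with rapidly oscillating random coefficients. \emph{Colloq. Math. Soc. J\'anos Bolyai} 27, 1979.

\bibitem{PFF} S. Papanikolaou, R. M. Fernandes, E. Fradkin, P. W. Phillips, J. Schmalian and R. Sknepnek. Universality of liquid-gas Mott transitions at finite temperatures. \emph{Phys. Rev. Lett.} 100, 2008.

\bibitem{Pei} Pei. Polynomial one-arm decay for the critical Ising model in dimension three. arXiv:2612.12311.

\bibitem{SBMG} J. V. Sengers, D. Bedeaux, P. Mazur and S. C. Greer. Behavior of the dielectric constant of fluids near a critical point. \emph{Physica A} 104, 1980.

\bibitem{SH} G. Stell and J. S. H{\o}ye. Dielectric constant and mean polarizability in the critical region. \emph{Phys. Rev. Lett.} 33, 1974.

\end{thebibliography}

\end{document}
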